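\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,amsfonts,indentfirst}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\oo}{\infty}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
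\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Type II Blow-Up Below The Joseph--Lundgren Exponent For A
Semilinear Parabolic Equation With A Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Positive solutions of $u_t=\Delta u+V(x)|u|^{p-1}u$ with type II
blow-up at a single point are constructed for every $N\ge4$ and every
$p>\frac{N+1}{N-3}$. The smooth bounded domain, the blow-up point and
the smooth positive potential are arbitrary, and the result is new
also for $V\equiv1$. Below the Joseph--Lundgren exponent, where radial
blow-up is of type I by a theorem of Matano and Merle, type II blow-up
at a finite point was known for at most two supercritical exponents in
each dimension. The rates obtained are $(T-t)^{-\gamma/(p-1)}$ with
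$\gamma$ in a dense subset of $(1,2)$, although the solutions converge
to a bounded profile in similarity variables.

Key words: Blow-Up rate, Type II blow-up, Blow-Up set, Supercritical
exponent, Semilinear parabolic equations, Potential.
\end{abstract}

\section{Introduction}

The subject of this paper is the rate of blow-up for the problem
\begin{equation}\label{1.1}
\left\{
\begin{array}{ll}
u_t=\De u+V(x)|u|^{p-1}u & \ \ \mbox{in}\ \ \Om\times(0,T),\\
u(x,t)=0 & \ \ \mbox{on}\ \pa\Om\times(0,T),\\
u(x,0)=u_0(x) & \ \ \mbox{in}\ \ \Om.
\end{array}
\right.
\end{equation}
Here $p>1$, $u_0\in L^\oo(\Om)$, the potential $V\in C^1(\bar\Om)$ is
bounded, and $\Om$ is either a bounded smooth domain in $\R^N$ or
$\R^N$ itself, in which case the boundary condition is dropped. Let $T$
be the maximal existence time of the classical solution. When $T<\oo$,
the blow-up set $B[u]$ consists of the points of $\bar\Om$ near which
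$u$ is unbounded as $t\uparrow T$. The blow-up is of \emph{type I} if
\begin{equation}\label{1.2}
\|u(\cdot,t)\|_{L^\oo(\Om)}\le C(T-t)^{-\beta},\qquad
\beta=\frac1{p-1},
\end{equation}
and of \emph{type II} otherwise. The Sobolev and Joseph--Lundgren
exponents in dimension $N\ge3$ are
\[
p_S(N)=\frac{N+2}{N-2},\qquad
p_{JL}(N)=\begin{cases}\oo,& N\le10,\\[1mm]
1+\dfrac4{N-4-2\sqrt{N-1}},& N\ge11.\end{cases}
\]

To decide for which $p$ the estimate \eqref{1.2} holds is a central
problem of blow-up theory; see \cite[Section 23]{qs}. For $V\equiv1$ and
$p<p_S(N)$ it always holds, by the works of Giga--Kohn \cite{gk2},
Giga--Matsui--Sasayama \cite{gms}, Quittner \cite{q} and
Miura--Takahashi--Zhanpeisov \cite{mtz}. Cheng--Zheng \cite{cz} proved
it in the same range for positive potentials on convex domains. For
$V\equiv1$ it can fail when $p=p_S(N)$, see e.g.\ \cite{sc}, and when
$p\ge p_{JL}(N)$, see Herrero--Vel\'azquez \cite{hv} and
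\cite{mi1,se,co,cmr}.

The intermediate range $p_S(N)<p<p_{JL}(N)$ contains all supercritical
exponents when $N\le10$. In this range, for $V\equiv1$, Matano--Merle
\cite{mm1,mm2} proved \eqref{1.2} for radial solutions in a ball, and in
$\R^N$ under additional assumptions; see also \cite{mi2}. Without radial
symmetry, type II blow-up at a finite point has been found, as far as we
know, for two exponents only. Del Pino--Musso--Wei \cite{dmw} obtained
it for $p=\frac{N+1}{N-3}$, $N\ge7$, on the boundary of special
non-convex domains. Del Pino--Musso--Wei--Zhou \cite{dmwz} obtained it
for $p=3$, $N\ge5$; see also \cite{dlmwz}. Both exponents are Sobolev
critical in a lower dimension, and both constructions rest on the
corresponding Aubin--Talenti bubble. Recently Quittner--Souplet
\cite{qs2} found type II solutions in $\R^N$ for all $p>p_S(N)$. These
arise from non-decaying data made of infinitely many distant bumps, and
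they blow up at space infinity.

Thus, apart from those two exponents, it has remained open whether
\eqref{1.2} can fail in the intermediate range in a bounded domain, or
at a finite point. We show that it fails for every
$p>\frac{N+1}{N-3}$, whatever the domain and the potential.

\begin{thm}\label{thm1}
Let $N\ge4$ and $p>\frac{N+1}{N-3}$. There is a number
$\mu=\mu(N,p)>0$ with the following property. Let $a\in\Om$, let $V$ be
positive and $C^\oo$ near $a$, and let $\gamma\in(1,2)$ be such that
$\mu\gamma$ is rational. Then there exists a nonnegative
$u_0\in C_c^\oo(\Om)$ for which the solution of \eqref{1.1} blows up at
a finite time $T$, with $B[u]=\{a\}$ and
\begin{equation}\label{1.3}
\lim_{t\uparrow T}\,(T-t)^{\frac\gamma{p-1}}
\|u(\cdot,t)\|_{L^\oo(\Om)}\in(0,\oo).
\end{equation}
In particular, the blow-up is of type II.
\end{thm}

The construction starts from a self-similar solution in a lower
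dimension. Fix an integer $d$ with
\begin{equation}\label{1.4}
3\le d\le N-1,\qquad p_S(d)<p<p_{JL}(d).
\end{equation}
The least $d\ge3$ with $p>p_S(d)$ will do, because
$p_S(N-1)=\frac{N+1}{N-3}$ and $p_S(d-1)<p_{JL}(d)$ for $d\ge11$. Let
$L|y|^{-2\beta}$ be the singular steady state in $\R^d$, so that
$L^{p-1}=2\beta(d-2-2\beta)$. Besides standard elliptic and parabolic
theory, we use only the following known result.

\begin{thmA}[Lepin \cite{le}, Galaktionov--V\'azquez \cite{gv}]
If $d\ge3$ and $p_S(d)<p<p_{JL}(d)$, there is a smooth positive radial
function $\Phi$ on $\R^d$ such that
\begin{equation}\label{1.5}
\De\Phi-\frac12y\cdot\na\Phi-\beta\Phi+\Phi^p=0,\qquad
\ell:=\lim_{|y|\to\oo}|y|^{2\beta}\Phi(y)\in(0,L).
\end{equation}
\end{thmA}

One may take for $\Phi$ a profile which crosses $L|y|^{-2\beta}$ exactly
twice. That $\ell$ exists, is positive and differs from $L$ can also be
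read in \cite[Lemmas 2.1 and 3.2]{pq}. The number $\mu$ of Theorem
\ref{thm1} is the largest eigenvalue of the linearization of \eqref{1.5}
at $\Phi$.

Let us describe the mechanism, for $V\equiv1$ and $a=0$. Write
$x=(\xi,z)\in\R^d\times\R^{N-d}$. The solution
$(-t)^{-\beta}\Phi(\xi/\sqrt{-t})$ is the limit, as $\de\to0$, of smooth
entire solutions $U_\de(\xi,t)$, which rise to a height of order
$\de^{-\beta}$ near $t=0$ and then decay. We place one of them on each
slice $z=\mathrm{const}$:
\begin{equation}\label{1.6}
u(\xi,z,t)\approx U_{\de(z)}(\xi,\,t-T+|z|^q),\qquad
\de(z)=|z|^{\gamma q}.
\end{equation}
Only the slice $z=0$ blows up. Every other slice passes through its peak
\emph{before} time $T$, when $T-t\approx|z|^q$, and the height of this
peak is of order $(T-t)^{-\gamma\beta}$. If $\gamma<2-2/q$, the peak
travels toward the origin so fast that diffusion in $z$ is a lower order
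effect. If $q$ and $\mu\gamma q$ are even integers, the right side of
\eqref{1.6} is smooth across $z=0$.

The difficulty is that $\Phi$ is unstable, so each slice amplifies
errors by a large negative power of $\de$. We first correct \eqref{1.6}
to arbitrarily high order in a region which reaches almost up to the
peak. An explicit comparison function then reduces the control of all
slices to one weighted $L^2$ estimate in similarity variables. Finally,
this estimate is obtained by adjusting finitely many parameters in the
initial datum.

Entire solutions which rise and decay in this way are due to
Fila--Yanagida \cite{fy}. We construct ours anew because we need its full
expansion as $t\to-\oo$. Letting the parameters of a lower dimensional
profile depend on the remaining variables is the idea of the anisotropic
constructions of Merle--Rapha\"el--Szeftel \cite{mrs}, where a
self-similar profile gives type I blow-up, and of
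Collot--Merle--Rapha\"el \cite{cmr}, where a type II profile with
$p>p_{JL}$ gives type II blow-up. Solutions with high but finite peaks
are also the building blocks in \cite{qs2}. The final topological
argument is of the kind used in \cite{hv,bk,mz}.

Our second aim is to describe these solutions near the singularity. We
write $f\asymp g$ when $f/g$ lies between two positive constants.

\begin{thm}\label{thm2}
Under the assumptions of Theorem \ref{thm1}, let $q$ be an even integer
such that $q(2-\gamma)>2$ and $\mu\gamma q$ is an even integer. The
solution can be chosen so that, for $x=a+(\xi,z)$ near $a$ and
$T/2\le t<T$,
\begin{equation}\label{1.7}
u(x,t)\asymp\Bigl(|\xi|^2+\bigl|\,T-t-|z|^q\bigr|
+|z|^{\gamma q}\Bigr)^{-\beta},
\end{equation}
and so that, locally uniformly in $Y=(y,\zeta)\in\R^d\times\R^{N-d}$,
\begin{equation}\label{1.8}
\lim_{t\uparrow T}\,(T-t)^\beta u(a+Y\sqrt{T-t},t)=V(a)^{-\beta}\Phi(y).
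\end{equation}
\end{thm}

For data $u_0=M\vf$, the blow-up time $T(M)$ was studied in
\cite{cer,cz} as $M\to\oo$. When $V\equiv1$, our solutions occur at the
least value of $M$ for which $T(M)$ is finite.

\begin{thm}\label{thm3}
Let $V\equiv1$. The initial datum $\vf$ of Theorems \ref{thm1} and
\ref{thm2} can be chosen so that $T(M)\le T(1)<\oo$ for $M\ge1$, while
for $0<M<1$ the solution with datum $M\vf$ is global and tends to zero
uniformly.
\end{thm}

\begin{rem}
Theorem \ref{thm1} applies, for instance, to $u_t=\De u+u^p$ in the unit
ball of $\R^4$ for every $p>5$. All radial blow-up solutions of that
problem are of type I by \cite{mm1}. Since the admissible $\gamma$
accumulate at $1$, there is also no gap between type I and type II
rates.
\end{rem}

\begin{rem}
For radial solutions with $p>p_S(N)$, type II blow-up is characterized
by convergence to a singular steady state in similarity variables
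\cite{mm2}. By \eqref{1.8}, nothing of this kind holds without symmetry:
our solutions obey the type I bound in every region
$|x-a|\le C\sqrt{T-t}$. In this respect they resemble the degenerate
neckpinches of mean curvature flow \cite{av}.
\end{rem}

\begin{rem}
We do not treat $p_S(N)<p\le\frac{N+1}{N-3}$, nor $N=3$. In these cases
all bounded self-similar profiles in dimensions $d\le N-1$ are constant
\cite{gk1}, so the construction cannot start.
\end{rem}

In what follows $C$ stands for positive constants whose values may vary.
They never depend on the initial time $t_0$ or on the parameter $f$
introduced in Section 2. We put $\rho(y)=e^{-|y|^2/4}$ in any dimension,
and fix a smooth $\chi:[0,\oo)\to[0,1]$ with $\chi=1$ on $[0,1]$ and
$\chi=0$ on $[2,\oo)$.

\section{Type II Blow-Up Rates}

This section contains the proof of Theorem \ref{thm1}. Fix $\ell_1$,
$\ell_2$ and $c$ with
\[
\ell<\ell_1<\ell_2<L,\qquad 2\beta c=L^{p-1}-\ell_2^{p-1}.
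\]
We shall often use the following identity. If $c_1,c_2$ do not depend on
$(\xi,t)$ and $S=|\xi|^2+c_1t+c_2>0$, then
\begin{equation}\label{id}
(\pa_t-\De_\xi)S^{-\beta}
=\Bigl[L^{p-1}-\beta c_1+4\beta(\beta+1)\Bigl(1-\frac{|\xi|^2}S\Bigr)
\Bigr]S^{-\beta-1}.
\end{equation}

\subsection{An entire solution in $\R^d$}

The operator
\[
\cA=\De-\frac12y\cdot\na-\beta+p\Phi^{p-1}
\]
is self-adjoint in $L^2_\rho(\R^d)$, with form domain $H^1_\rho$ and
compact resolvent. Let $\mu$ be its largest eigenvalue and $\psi>0$ an
associated eigenfunction. Since $\cA\Phi=(p-1)\Phi^p>0$, we have
$\mu>0$. For $\la>\mu$ the resolvent $(\la-\cA)^{-1}$ preserves
positivity.

\begin{prop}\label{pU}
There is a smooth positive solution $U$ of $U_t=\De U+U^p$ in
$\R^d\times\R$ with the following properties.

{\rm(i)} For all sufficiently negative $t$,
\[
U(\xi,t)=(-t)^{-\beta}W\bigl(\xi/\sqrt{-t},(-t)^{-\mu}\bigr),\qquad
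W(y,\theta)=\sum_{j\ge0}\theta^j\phi_j(y),\quad\phi_0=\Phi.
\]
Here $W$ is holomorphic in a disc $|\theta|<\theta_0$, and $W$ and each
of its $y$-derivatives have polynomial growth in $y$, uniformly in
$\theta$.

{\rm(ii)} $U\asymp(1+|t|+|\xi|^2)^{-\beta}$ and
$|\pa_t^i\na^jU|\le C_{ij}(1+|t|+|\xi|^2)^{-\beta-i-j/2}$ for all $i,j$.

{\rm(iii)} There is $R_0>c$ such that
$U\le\ell_1(|\xi|^2+ct)^{-\beta}$ whenever $|\xi|^2+R_0t\ge0$ and
$(\xi,t)\ne(0,0)$.

{\rm(iv)} $U_*:=\max U>\ell_2c^{-\beta}$.
\end{prop}

\subsubsection{The linearized operator}

Let $\cP$ be the algebra of smooth functions on $\R^d$ whose derivatives
of all orders $\ge0$ have polynomial growth. Let $\cP[s]$ be the
polynomials in $s$ with coefficients in $\cP$. Since
$\Phi\asymp(1+|y|)^{-2\beta}$, interior estimates for \eqref{1.5} on
balls of radius $(1+|y|)^{-1}$ show that every real power of $\Phi$
belongs to $\cP$.

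\begin{lem}\label{lA}
Let $\la\in\R$.

{\rm(i)} If $\phi$ is in the domain of $\cA$ and $(\la-\cA)\phi\in\cP$,
then $\phi\in\cP$. Moreover $\psi\le C\Phi$.

{\rm(ii)} For each $f\in\cP[s]$ there is $\phi\in\cP[s]$ with
$(\pa_s+\la-\cA)\phi=f$.
\end{lem}

\textbf{Proof.} Integration by parts gives
\[
\int|y|^2g^2\rho\,dy\le16\int|\na g|^2\rho\,dy+4d\int g^2\rho\,dy,
\qquad g\in H^1_\rho.
\]
Suppose that $g\in H^1_\rho$ is smooth, $(\la-\cA)g\le0$ for $|y|>R_1$,
and $g\le0$ for $|y|=R_1$. Testing with $g_1=g_+1_{\{|y|>R_1\}}$ yields
$\int|\na g_1|^2\rho\le C_\la\int g_1^2\rho$, and hence
$R_1^2\int g_1^2\rho\le(16C_\la+4d)\int g_1^2\rho$. So $g\le0$ in
$\{|y|>R_1\}$, provided that $R_1$ is large.

If $j$ is a large even integer, then $(\la-\cA)|y|^j\ge|y|^j$ for large
$|y|$. Taking $g=\pm\phi-C|y|^j$ we see that $\phi$ has polynomial
growth, and interior estimates give $\phi\in\cP$. Likewise
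$(\mu-\cA)\Phi=(\mu-(p-1)\Phi^{p-1})\Phi\ge0$ for large $|y|$, and the
choice $g=\psi-C\Phi$ completes the proof of (i).

For (ii), write $f=f_0+f_1$, where the coefficients of $f_0$ lie in
$\ker(\la-\cA)$ and those of $f_1$ are orthogonal to this kernel. Let
$G$ be the inverse of $\la-\cA$ on the orthogonal complement. The finite
sum
\[
\phi=\int_0^sf_0\,ds'+\sum_{j\ge0}(-\pa_s)^jG^{j+1}f_1
\]
solves the equation, and it lies in $\cP[s]$ by (i). \qed

\subsubsection{Proof of Proposition \ref{pU}}

\textbf{Step 1.} Construction of $W$.

Normalize $\psi$ so that $\psi\le\Phi$, and put $\|f\|_*=\sup|f|/\psi$.
We solve
\begin{equation}\label{W}
\mu\theta W_\theta=\De W-\frac12y\cdot\na W-\beta W+W^p
\end{equation}
by setting $\phi_1=-\psi$ and, for $j\ge2$,
\[
(j\mu-\cA)\phi_j=\sum_{i=2}^j\binom pi\Phi^{p-i}
\sum_{\substack{j_1+\dots+j_i=j\\ j_1,\dots,j_i\ge1}}
\phi_{j_1}\cdots\phi_{j_i}.
\]
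Positivity of the resolvent gives
$\|(j\mu-\cA)^{-1}f\|_*\le\|f\|_*/\mu$. Also
$|\binom pi|\Phi^{p-i}\psi^i\le C\psi$ uniformly in $i\ge2$. By
induction, $\|\phi_j\|_*$ is at most the $j$-th Taylor coefficient of
the solution $g(\theta)$ of
\[
g=\theta+\frac C\mu\,\frac{g^2}{1-g},\qquad g(0)=0,
\]
which is holomorphic near $0$ by the implicit function theorem. So the
series converges for small complex $\theta$, it solves \eqref{W} in the
sense of distributions, and
\begin{equation}\label{Wm}
W=\Phi-\theta\psi\,(1+O(\theta)),\qquad W_\theta=-\psi\,(1+O(\theta))
\end{equation}
uniformly in $y$. In particular $|W-\Phi|\le\Phi/2$ for small $\theta$.
Apply alternately interior elliptic estimates to \eqref{W} and Cauchy's
formula in $\theta$. This gives polynomial bounds for all
$y$-derivatives of $W$ on any smaller disc.

\textbf{Step 2.} Continuation up to $t=0$.

Define $U$ by the formula in (i) for very negative $t$, and continue it
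by solving the Cauchy problem. Put $w(y,s)=(-t)^\beta U(y\sqrt{-t},t)$
with $s=-\log(-t)$. By \eqref{Wm}, for very negative $s$ the function
$w=W(y,e^{\mu s})$ satisfies $0<w<\Phi$ and decreases in $s$. By
comparison, $U$ exists for all $t<0$ and $w$ is nonincreasing for all
$s$. Its limit $w_\oo$ solves the equation in \eqref{1.5}, and
$0\le w_\oo<\Phi$. Testing each of the two equations with the other
solution, we find
\[
\int w_\oo\Phi\,(\Phi^{p-1}-w_\oo^{p-1})\rho\,dy=0.
\]
Hence $w_\oo=0$. The convergence is uniform because $\Phi$ vanishes at
infinity. Thus $\|U(\cdot,t)\|_{L^\oo}<\beta^\beta(-t)^{-\beta}$ for some
$t<0$. Comparison with the solution $\beta^\beta(\ve-t)^{-\beta}$, for a
small $\ve>0$, shows that $U$ is bounded up to $t=0$.

\textbf{Step 3.} Global bounds.

From $w<\Phi$ we obtain (iii) for $t<0$, the upper bound for $U$ in (ii)
for $t\le0$, and $U(\xi,0)\le\ell|\xi|^{-2\beta}$. As $U(\cdot,0)$ is
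bounded, $U(\xi,0)\le\ell_1(|\xi|^2+\ve)^{-\beta}$ for a small $\ve>0$.
By \eqref{id}, $\ell_1(|\xi|^2+ct+\ve)^{-\beta}$ is a supersolution for
$t\ge0$. So $U$ is global, and both upper bounds hold for $t\ge0$ too.

The lower bound in (ii) follows from $W\ge\Phi/2$ for $t\le t'$, where
$t'$ is very negative. For $t>t'$ it follows from
$U(\cdot,t)\ge e^{(t-t')\De}U(\cdot,t')$, on restricting the heat kernel
to a ball of radius $\sqrt{t-t'}$. The derivative bounds come from
interior estimates on parabolic cylinders of radius
$\frac14(1+|t|+|\xi|^2)^{1/2}$, on which the rescaled solution is
bounded above and below.

Finally, (i)--(iii) are preserved, with the same $\ell_1$, $c$ and
$R_0$, when $U$ is replaced by $\ve^{-\beta}U(\xi/\sqrt\ve,t/\ve)$. For
small $\ve$ we get (iv). \qed

\subsection{The approximate solution}

We translate so that $a=0$. The solution will start at a time $t_0<0$
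and blow up at $t=0$, so $T=|t_0|$. Let $r\in(0,1)$ be such that $V$ is
smooth and positive on $\bar B_{2r}\subset\Om$. There the function
$v=V^\beta u\ge0$ has to solve
\begin{equation}\label{F}
F(v):=v_t-\De_\xi v-v^p-Ev=0,\qquad E=\De_z+b\cdot\na_x+b_0,
\end{equation}
with the smooth coefficients $b=-2\beta\na\log V$ and
$b_0=V^\beta\De V^{-\beta}$.

Take $q$ as in Theorem \ref{thm2}; this is possible since $\mu\gamma$ is
rational. Put
\[
m=\gamma q,\qquad k=\mu m,\qquad
\nu=\min\Bigl\{\frac14,\ \frac{q-1}m-\frac12\Bigr\}.
\]
Then $q$ and $k$ are even, $4\le q<m<2q-2$, and $\nu>0$. On the cylinder
$\cC=\bar B_r\times[t_0,0)$ we define
\[
\de=|z|^m,\quad \tau=-t-|z|^q,\quad \si=\tau+2\de,\quad
\La=|\xi|^2+|\tau|+\de,\quad Q=\frac{|\xi|^2+\de}\si ,
\]
the last one where $\si>0$. We take $r$ so small that $2\de\le|z|^q$,
and therefore $\si\le|t|$.

Let $U_\de(\xi,t)=\de^{-\beta}U(\xi/\sqrt\de,t/\de)$. The first
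approximation is
\[
v_0(\xi,z,t)=U_{\de(z)}(\xi,-\tau).
\]
Where $\tau>0$ and $\de/\tau$ is small, Proposition \ref{pU}(i) gives
\begin{equation}\label{v0W}
v_0=\tau^{-\beta}W\bigl(\xi/\sqrt\tau,\ |z|^k\tau^{-\mu}\bigr).
\end{equation}
Hence $v_0$ extends smoothly across $z=0$. By Proposition \ref{pU}(ii),
\begin{equation}\label{v0}
v_0\asymp\La^{-\beta}\quad\mbox{and}\quad F(v_0)=-Ev_0
\qquad\mbox{in }\cC.
\end{equation}

With $R=\max\{R_0,\ 2c+8(\beta+1),\ 4d+2\}$ we introduce two subsets of
$\cC$,
\[
\cK=\{|\xi|^2<R(\tau+\de)\},\qquad
\cD=\{\si>0,\ Q<\log^2\si\}.
\]
Closures and boundaries are taken relative to $\cC$. The number $|t_0|$
is always assumed small, and it is chosen after all other constants. We
write $g=\tO(\si^\om)$ if $|g|\le C\si^\om|\log\si|^C$, and likewise
with $\tau$ in place of $\si$. The symbol $o(1)$ denotes a quantity
which tends to zero as $t\uparrow0$, uniformly in all other variables
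including $t_0$.

In $\bar\cK$ we have $\si\ge\de+|\xi|^2/R$. Since $\si=|t|$ at $x=0$, it
follows that
\begin{equation}\label{K}
\si>0,\quad\de\le\si,\quad Q\le R,\quad\La\asymp\si
\qquad\mbox{in }\bar\cK.
\end{equation}
In particular $\bar\cK\subset\cD$. In $\cD$ we have
$|\xi|^2+|z|^m<\si\log^2\si$. So the time slices of $\cD$ shrink to the
origin as $t\uparrow0$, and $\si$ is bounded away from zero on
$\cD\cap\{t\le t'\}$ for each $t'<0$. Since $(q-1)/m\ge\frac12+\nu$ and
$(q-2)/m\ge2\nu$, we also have in $\cD$
\begin{equation}\label{D}
\frac\si2\le\La=\tO(\si),\qquad |z|^{q-1}=\tO(\si^{\frac12+\nu}),\qquad
|z|^{q-2}=\tO(\si^{2\nu}).
\end{equation}
Up to constants, the last two quantities bound the first and the second
$z$-derivatives of $\tau$, $\de$ and $\si$.

\begin{prop}\label{papp}
Let $\frac1m<\alpha<\frac14$ and $K>0$, and put
$\cI_j=\cD\cap\{\tau>0,\ |z|<j\tau^\alpha\}$. There is a smooth function
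$v_1$ on $\cC$, independent of $t_0$, such that
\begin{align}
v_1&=(1+o(1))\,v_0&&\mbox{in }\cD,\label{a1}\\
F(v_1)&=O(\si^K)&&\mbox{in }\cI_1,\label{a2}\\
F(v_1)&=\tO(\si^{2\nu-\beta-1})&&\mbox{in }\cD\setminus\cI_1.\label{a3}
\end{align}
\end{prop}

\textbf{Proof.} \textbf{Step 1.} The error of $v_0$ in
$\cD\setminus\cI_1$.

In this set $\tau\le|z|^{1/\alpha}$ and $\de\le|z|^{1/\alpha}$. Hence
$\si\le3|z|^{1/\alpha}$, which gives
\begin{equation}\label{zl}
|z|\ge\si^\alpha/2\qquad\mbox{in }\cD\setminus\cI_1.
\end{equation}
Since $\de\pa_\de U_\de=-(\beta+\frac12\xi\cdot\na+t\pa_t)U_\de$,
Proposition \ref{pU}(ii) yields
$|(\de\pa_\de)^j\pa_t^iU_\de|\le C\La^{-\beta-i}$ at $(\xi,-\tau)$. By
the chain rule, \eqref{D} and \eqref{zl},
\[
|\na_z^jv_0|\le C\La^{-\beta}
\Bigl(\frac{|z|^{q-1}}\La+\frac1{|z|}\Bigr)^j
=\tO\bigl(\si^{-\beta-j(\frac12-\nu)}\bigr),\qquad j=1,2.
\]
Also $|\na_\xi v_0|\le C\si^{-\beta-1/2}$. Therefore
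$F(v_0)=\tO(\si^{2\nu-\beta-1})$ in $\cD\setminus\cI_1$.

\textbf{Step 2.} Expansions in $\cI_3$.

In Steps 2 and 3 we write $y=\xi/\sqrt\tau$ and $s=-\log\tau$. In
$\cI_3$ we have $\de\le C\tau^{\alpha m}=o(1)\tau$, so
$\si=(1+o(1))\tau$ and $|y|\le2s$. By a \emph{term of order $\om$} we
mean a function
\[
z^l\tau^\la\phi(y,s),\qquad \phi\in\cP[s],\quad\alpha|l|+\la=\om,
\]
where $l$ is a multi-index and $\la\in\R$. It is $\tO(\tau^\om)$ in
$\cI_3$.

We say that a function $g$ on $\cI_3$ belongs to $\cT_\om$ if there is a
family of terms of orders $\ge\om$ with the following property. For each
$\om'$ only finitely many of them have order less than $\om'$, and their
sum differs from $g$ by $\tO(\tau^{\om'})$. These classes are linear
spaces, and $\cT_\om\cT_{\om'}\subset\cT_{\om+\om'}$. The coordinates
$\xi_i$ and $z_i$ are terms of orders $\frac12$ and $\alpha$, so smooth
functions of $x$ belong to $\cT_0$ by Taylor's formula. Taylor's formula
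also shows that $G(g_1,g_2)\in\cT_\ve$ if $\ve>0$, $g_1,g_2\in\cT_\ve$,
and $G$ is smooth near the origin with $G(0,0)=0$.

A $\xi$-derivative lowers the order of a term by $\frac12$. A
$z$-derivative at fixed $(\xi,t)$ falls either on $z^l$ or on $\tau$.
Because $|z|^q$ is a polynomial, it produces finitely many terms, whose
order is lower by $\alpha$ or by $1-\alpha(q-1)$. Both numbers are at
most $\frac12-\nu$. Consequently
\begin{equation}\label{E}
E\ \mbox{ maps every term of order }\ge\om\mbox{ into }\cT_{\om-1+2\nu}.
\end{equation}

Let $\ve_0=\alpha k-\mu=\mu(\alpha m-1)>0$ and $\theta=|z|^k\tau^{-\mu}$.
By \eqref{v0W}, for every $J\ge1$,
\[
v_0=\sum_{j<J}\tau^{-\beta}\theta^j\phi_j(y)
+\tau^{-\beta}\theta^JW_J(y,\theta),
\]
where $W_J$ has the regularity and growth stated for $W$ in Proposition
\ref{pU}(i). The $j$-th summand is a finite sum of terms of order
$j\ve_0-\beta$. The remainder and its $x$-derivatives up to second order
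are $\tO(\tau^{J\ve_0-\beta-1})$. As $J$ is arbitrary, \eqref{v0} and
\eqref{E} give
\begin{equation}\label{start}
\tau^\beta\Phi(y)^{-1}v_0-1\in\cT_{\ve_0},\qquad
F(v_0)\in\cT_{2\nu-\beta-1}.
\end{equation}

\textbf{Step 3.} Successive corrections.

Put $\ve=\min\{\ve_0,2\nu\}$. Suppose that $g$ is a finite sum of terms
of orders $\ge2\nu-\beta$, and that $F(v_0+g)\in\cT_{\om-1}$ for some
$\om\ge2\nu-\beta$. By \eqref{start} this holds for $g=0$ and
$\om=2\nu-\beta$. Let $f$ be the sum of the terms of order less than
$\om$ in the expansion of $F(v_0+g)$. We have
\[
\bigl(\pa_t-\De_\xi-p\tau^{-1}\Phi^{p-1}(y)\bigr)
\bigl(z^l\tau^\la\phi\bigr)
=z^l\tau^{\la-1}(\pa_s-\la-\beta-\cA)\phi.
\]
So Lemma \ref{lA}(ii) provides a finite sum $\hat g$ of terms of orders
$\ge\om$ such that
$(\pa_t-\De_\xi-p\tau^{-1}\Phi^{p-1})\hat g=-f$. Write
$v_0+g=\tau^{-\beta}\Phi\,(1+g_1)$ and $\hat g=\tau^{-\beta}\Phi\,g_2$.
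Then $g_1,g_2\in\cT_\ve$, and
\[
F(v_0+g+\hat g)=\bigl(F(v_0+g)-f\bigr)-E\hat g
-p\tau^{-1}\Phi^{p-1}\hat g
\int_0^1\bigl[(1+g_1+\vartheta g_2)^{p-1}-1\bigr]d\vartheta .
\]
Each of the three expressions on the right lies in $\cT_{\om-1+\ve}$.
Thus $\om$ has been improved to $\om+\ve$. After finitely many
repetitions we obtain $g$ with $F(v_0+g)=O(\tau^K)$ in $\cI_3$.

\textbf{Step 4.} Definition of $v_1$.

Set $v_1=v_0+\tilde g$, where $\tilde g=\chi(|z|/\tau^\alpha)g$ for
$\tau>0$ and $\tilde g=0$ for $\tau\le0$. This function is smooth,
because $z\ne0$ at the points of $\cC$ where $\tau=0$. Step 3 gives
\eqref{a2}. In $\cD$ the function $\tilde g$ vanishes outside $\cI_2$
and is $\tO(\si^{2\nu-\beta})$. So \eqref{v0} and \eqref{D} give
\eqref{a1}. On the cut-off factor, a time derivative costs at most
$C\tau^{-1}$ and a space derivative at most $C\tau^{-1/2}$. Hence
\[
F(v_1)-F(v_0)=(\pa_t-\De_\xi-E)\tilde g-(v_1^p-v_0^p)
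=\tO(\si^{2\nu-\beta-1})
\]
in $\cD$, and \eqref{a3} follows from Step 1. \qed

\subsection{Comparison functions}

\subsubsection{Bounds outside $\cK$}

Outside $\cK$ we shall only need the size of the solution, and the
condition $\ell<L$ lets us control it by explicit functions. Put
\[
S_1=|\xi|^2-c\tau,\qquad S_2=|\xi|^2-(2d+1)\tau,\qquad
\bar v=\ell_2S_1^{-\beta}.
\]

\begin{lem}\label{lout}
If $r$ is small, then in $\cC\setminus\cK$ we have
\[
S_1\asymp S_2\asymp\La,\qquad S_1\ge c\de,\qquad
v_0\le\frac{\ell_1}{\ell_2}\,\bar v,
\]
and moreover $F(\bar v)\ge0$ and $F(\ve S_2^{-\beta})\le0$ for every
$\ve>0$.
\end{lem}

\textbf{Proof.} Here $|\xi|^2\ge R(\tau+\de)$. If $\tau\ge0$, then
$|\xi|^2/2\le S_i\le|\xi|^2$ and $\La\asymp|\xi|^2$. If $\tau<0$, then
$S_i\asymp|\xi|^2+|\tau|$ and $\de\le|\tau|+|\xi|^2/R$. In both cases
$S_i\asymp\La$. From $|\xi|^2\ge c(\tau+\de)$ we get $S_1\ge c\de$. The
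bound for $v_0$ is Proposition \ref{pU}(iii), which is invariant under
scaling and persists as $\de\to0$.

Next, $|\xi|^2/S_1-1\le c/(R-c)\le c/(8\beta+8)$. By \eqref{id} and the
definition of $c$,
\[
\bar v_t-\De_\xi\bar v-\bar v^p\ge\tfrac12\beta c\,\ell_2S_1^{-\beta-1},
\qquad
(\pa_t-\De_\xi)S_2^{-\beta}\le-\beta S_2^{-\beta-1}.
\]
On the other hand,
\[
|ES_i^{-\beta}|\le CS_i^{-\beta-1}
\Bigl(\frac{|z|^{2q-2}}{S_i}+|z|^{q-2}+|x|+S_i\Bigr).
\]
Since $|z|^m/C\le S_i\le C|x|^2$ and $m<2q-2$, the last factor is as
small as we wish when $r$ is small. \qed

\subsubsection{Bounds in $\cD$}

We now fix $r$, and then the remaining constants in the following order.
By \eqref{v0} and Lemma \ref{lout} there is $C_0$ such that
\begin{equation}\label{C0}
2v_0\le C_0\La^{-\beta}\ \mbox{ in }\cC,\qquad
\bar v\le C_0\La^{-\beta}\ \mbox{ in }\cC\setminus\cK.
\end{equation}
Let $C_*=2p(2C_0)^{p-1}$, and let $n\ge m(C_*+3)$ be an even integer.
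With $Y=(y,\zeta)\in\R^d\times\R^{N-d}$, the operator
\[
\cL=\De_Y-\frac12Y\cdot\na_Y-\beta+p\Phi^{p-1}(y)
\]
is self-adjoint and bounded above in $L^2_\rho(\R^N)$, and it has compact
resolvent. Its spectrum being discrete, we can choose
$\alpha\in(\frac1m,\frac14)$ so that
\begin{equation}\label{alpha}
n\Bigl(\alpha-\frac1m\Bigr)<\nu,\qquad
-K\notin\operatorname{spec}\cL,\quad\mbox{where }
K=\nu+n\Bigl(\frac12-\alpha\Bigr).
\end{equation}
Let $v_1$ be given by Proposition \ref{papp} for these $\alpha$ and $K$.
In $\bar\cD$ define
\[
Z=\frac{|z|}{\sqrt\si},\qquad
\Psi=\si^{K-\beta}\bigl(Z^n+e^{Q/16}\bigr),\qquad
\cM=\pa_t-\De_\xi-E-\frac{C_*}\si .
\]

\begin{lem}\label{lin}
There is $A>0$ such that, for small $|t_0|$,

{\rm(i)} $\cM\Psi\ge\Psi/\si\ge|F(v_1)|$ in
$\cD\cap\{|x|\ge A\sqrt{-t}\}$;

{\rm(ii)} $\Psi=o(1)\,v_0$ in $\bar\cK$;

{\rm(iii)} $\Psi\ge\si^{-\beta-1}$ in
$\bar\cD\cap\{Q\ge\frac12\log^2\si\}$.
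\end{lem}

\textbf{Proof.} Write $\Psi=\Psi_1+\Psi_2$, where
$\Psi_1=\si^{K-\beta}Z^n=\si^{\nu-\beta-\alpha n}|z|^n$. By \eqref{D},
\[
(\pa_t-\De_\xi)\Psi_1=(\alpha n+\beta-\nu)\frac{\Psi_1}\si,\qquad
|E\Psi_1|\le\si^{K-\beta-1}\bigl(CZ^{n-2}+o(1)(1+Z^n)\bigr).
\]
As $\alpha n-\nu-C_*\ge\frac{11}4$, Young's inequality gives
$\cM\Psi_1\ge\si^{K-\beta-1}(2Z^n-C)$. Again by \eqref{D},
$\na_z^jQ=\tO(\si^{-j(\frac12-\nu)})$ for $j=1,2$, while
$\na_\xi Q=\tO(\si^{-1/2})$. Hence $E\Psi_2=o(1)\Psi_2/\si$. Moreover
\[
(\pa_t-\De_\xi)\Psi_2
=\Bigl(\beta-K+\frac Q{16}-\frac d8-\frac{|\xi|^2}{64\si}\Bigr)
\frac{\Psi_2}\si\ge\Bigl(\frac Q{32}-C\Bigr)\frac{\Psi_2}\si .
\]
Altogether,
\[
\cM\Psi\ge\si^{K-\beta-1}\bigl(2Z^n+2e^{Q/16}-C\bigr)
\qquad\mbox{in }\cD.
\]
If $|x|\ge A\sqrt{-t}$, then $Z^2+Q\ge|x|^2/\si\ge A^2$. This gives the
first inequality in (i) for large $A$. The second one follows from
\eqref{a2} in $\cI_1$. In $\cD\setminus\cI_1$ it follows from
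\eqref{a3}, because there $\Psi_1\ge2^{-n}\si^{\nu-\beta}$ by
\eqref{zl}.

In $\bar\cK$, \eqref{K} gives $v_0\asymp\si^{-\beta}$ and
$\si^\beta\Psi\le\si^{\nu-n(\alpha-1/m)}+C\si^K$. So (ii) follows from
\eqref{alpha}. Finally, (iii) holds because $e^{(\log^2\si)/32}$ exceeds
every power of $1/\si$ as $\si\to0$. \qed

\subsection{Proof of Theorem \ref{thm1}}

From now on $Y=x/\sqrt{-t}$ and $s=-\log(-t)$ are the usual similarity
variables, $s_0=-\log(-t_0)$, and $\|\cdot\|$ is the norm of
$L^2_\rho(\R^N)$. For $|Y|\le2s/3$ we have $|z|^q=o(1)|t|$, and
therefore
\begin{equation}\label{sim}
\frac\tau{|t|},\ \frac\si{|t|}=1+o(1),\qquad
Q=(1+o(1))|y|^2+o(1)<\tfrac12\log^2\si,\qquad (x,t)\in\cI_1.
\end{equation}
By \eqref{v0W} and \eqref{a1},
\begin{equation}\label{v1lim}
|t|^\beta v_1\to\Phi(y)\quad\mbox{as }s\to\oo,
\mbox{ locally uniformly in }Y.
\end{equation}

Let $X$ be the finite dimensional space spanned by the eigenfunctions of
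$\cL$ with eigenvalues greater than $-K$, and let $\Pi$ be the
orthogonal projection onto $X$. Fix a linear map
$\Gamma:X\to C_c^\oo(\R^N)$ with
\[
\Pi\Gamma f=f,\qquad\|\Gamma f-f\|\le\|f\|.
\]
To get one, take $\Gamma_0:X\to C_c^\oo(\R^N)$ close to the inclusion
and put $\Gamma=\Gamma_0(\Pi\Gamma_0)^{-1}$. We enlarge $A$ so that all
the functions $\Gamma f$ are supported in $B_A$.

Choose a smooth function $0\le\eta\le1$ with compact support in the
slice $\cD\cap\{t=t_0\}$, equal to $1$ where $Q\le\frac12\log^2\si$. For
$f\in X$ with $\|f\|\le1$, let $u$ solve the equation and the boundary
condition in \eqref{1.1} for $t>t_0$, with
\begin{equation}\label{data}
u(x,t_0)=V(x)^{-\beta}\Bigl[\eta(x)v_1(x,t_0)
+|t_0|^{K-\beta}(\Gamma f)\bigl(x/\sqrt{|t_0|}\bigr)\Bigr],
\end{equation}
extended by zero. This datum belongs to $C_c^\oo(B_{r/2})$. By
\eqref{a1} and \eqref{v1lim}, the function $v=V^\beta u$ satisfies
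\begin{equation}\label{init}
0\le v\le(1+o(1))\,v_0\qquad\mbox{at }t=t_0.
\end{equation}
Put
\[
h=v-v_1,\qquad H(Y,s)=|t|^{\beta-K}h(x,t),\qquad w=\chi(4|Y|/s)\,H.
\]
By \eqref{sim}, $H(Y,s_0)=(\Gamma f)(Y)$ for $|Y|\le2s_0/3$, and
$w(\cdot,s_0)=\Gamma f$. In $\cD$,
\begin{equation}\label{h}
h_t-\De_\xi h-Eh-Ph=-F(v_1),\qquad
P=p\int_0^1(v_1+\vartheta h)^{p-1}d\vartheta .
\end{equation}
For $|Y|\le2s/3$ this becomes, in view of \eqref{a2},
\begin{equation}\label{H}
H_s=\De H-\frac12Y\cdot\na H+e^{-s/2}b\cdot\na H
+\bigl(K-\beta+e^{-s}P+e^{-s}b_0\bigr)H+O(e^{-s}).
\end{equation}

\subsubsection{A priori estimates}

\begin{prop}\label{pap}
Let $|t_0|$ be small. Suppose that $u$ exists on $[t_0,t_1]$, where
$t_1<0$, and that $\|w\|\le2$ on this interval. Then, for
$t_0\le t\le t_1$ and with constants independent of $t_1$,
\begin{align}
&|v-v_1|\le C\Psi\ \mbox{ in }\cD,\qquad
v=(1+o(1))\,v_0\ \mbox{ in }\bar\cK,\label{b1}\\
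&u\le C\ \mbox{ in }\Om\setminus B_{r/2},\qquad
u\le C|t_0|\ \mbox{ in }\Om\setminus B_r,\label{b2}\\
&v\le\bar v\ \mbox{ in }\cC\setminus\cK,\qquad
v\le C_0\La^{-\beta}\ \mbox{ in }\cC.\label{b3}
\end{align}
Moreover
\begin{equation}\label{b4}
w_s=(\cL+K)w+\cR,\qquad\|\cR\|=o(1).
\end{equation}
\end{prop}

\textbf{Proof.} By \eqref{init} and \eqref{C0}, $v\le C_0\La^{-\beta}$
at $t=t_0$. The function $\La$ is continuous and positive on $\cC$. By
continuity, it suffices to prove \eqref{b1}--\eqref{b3} on any interval
$[t_0,t']\subset[t_0,t_1]$ on which
\begin{equation}\label{boot}
v\le2C_0\La^{-\beta}\qquad\mbox{in }\bar B_r.
\end{equation}
On such an interval, \eqref{a1}, \eqref{C0} and $\La\ge\si/2$ give
\begin{equation}\label{P}
0\le P\le C_*/\si,\qquad|h|\le C\si^{-\beta}\qquad\mbox{in }\bar\cD.
\end{equation}

\textbf{Step 1.} Proof of \eqref{b1}.

For $|Y|\le2A$ we have $H=w$. There the coefficients and the source term
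of \eqref{H} are bounded, and so is $H(\cdot,s_0)$. Since $\|w\|\le2$,
the local $L^2$--$L^\oo$ estimate \cite[Chapter III]{lsu} gives
$|H|\le C$ for $|Y|\le A$. Hence, for some $C_1\ge1$,
\[
|h|\le C_1\Psi\qquad\mbox{for }|x|\le A\sqrt{-t}.
\]
Consider the other points of the parabolic boundary of
$\cD\cap\{|x|>A\sqrt{-t}\}$. At each of them, either $t=t_0$ and $h=0$,
or $Q\ge\frac12\log^2\si$. In the second case $|h|\le\Psi$ by \eqref{P}
and Lemma \ref{lin}(iii). Inside the region, \eqref{h}, \eqref{P} and
Lemma \ref{lin}(i) give
\[
(\pa_t-\De_\xi-E-P)(C_1\Psi\pm h)\ge C_1\cM\Psi-|F(v_1)|\ge0.
\]
The coefficients are bounded for $t\le t'$. So the maximum principle
yields $|h|\le C_1\Psi$ in $\cD$. The second part of \eqref{b1} follows
from Lemma \ref{lin}(ii) and \eqref{a1}.

\textbf{Step 2.} Proof of \eqref{b2}.

Since $\La\ge|\xi|^2+|z|^m$, \eqref{boot} gives $u\le C_2$ on
$|x|=r/2$. In $\Om\setminus B_{r/2}$ the initial datum is zero, and
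\[
C_2\,\chi(2|x|/r)+C_3(t-t_0)
\]
is a supersolution if $C_3$ is large and $C_3|t_0|\le1$. This proves
\eqref{b2}.

\textbf{Step 3.} Proof of \eqref{b3}.

We compare $v$ with $\bar v$ in $\cC\setminus\cK$. On $\pa\cK$ and at
$t=t_0$, \eqref{b1}, \eqref{init} and Lemma \ref{lout} give
$v\le(1+o(1))(\ell_1/\ell_2)\bar v\le\bar v$. On $|x|=r$ we have
$v\le C|t_0|\le\bar v$ by \eqref{b2}. Since $F(\bar v)\ge0$, we get
$v\le\bar v$. In $\cK$ we have $v\le2v_0$. Now \eqref{C0} gives
$v\le C_0\La^{-\beta}$, which improves \eqref{boot}. Thus
\eqref{b1}--\eqref{b3} hold on $[t_0,t_1]$.

\textbf{Step 4.} Proof of \eqref{b4}.

By \eqref{b1} and \eqref{sim}, $|H|\le Ce^{|Y|^2/15}$ for $|Y|\le2s/3$.
Apply the gradient estimate for \eqref{H} on parabolic cylinders of
radius $(1+|Y|)^{-1}$, using near $s=s_0$ that $\Gamma f$ is bounded in
$C^2$. We obtain
\[
|H|+|\na H|\le Ce^{|Y|^2/12}\qquad\mbox{for }|Y|\le s/2.
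\]
With $\tilde\chi=\chi(4|Y|/s)$, equation \eqref{H} gives
\begin{align*}
\cR={}&\tilde\chi\Bigl[\bigl(e^{-s}P-p\Phi^{p-1}+e^{-s}b_0\bigr)H
+e^{-s/2}b\cdot\na H+O(e^{-s})\Bigr]\\
&+\Bigl(\tilde\chi_s-\De\tilde\chi+\frac12Y\cdot\na\tilde\chi\Bigr)H
-2\na\tilde\chi\cdot\na H.
\end{align*}
Hence $|\cR|\le Ce^{|Y|^2/12}$, and this majorant lies in
$L^2_\rho(\R^N)$. On each bounded set of $Y$ we have
$|t|^\beta h=O(e^{-Ks})$. There \eqref{v1lim} shows that
$e^{-s}P\to p\Phi^{p-1}$, and so $\cR\to0$ as $s\to\oo$, uniformly in
$t_0$, $t_1$ and $f$. These two facts imply $\|\cR\|=o(1)$. \qed

\subsubsection{Choice of the initial datum}

\begin{prop}\label{ptop}
If $|t_0|$ is small, there is $f\in X$ with $\|f\|\le1$ for which $u$
exists on $[t_0,0)$ and satisfies \eqref{b1}--\eqref{b3} there.
\end{prop}

\textbf{Proof.} Let $\kappa>0$ be the distance from $-K$ to the spectrum
of $\cL$. Put $w_+=\Pi w$ and $w_-=w-w_+$. We take $|t_0|$ so small that
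$\|\cR\|\le\kappa/2$ in \eqref{b4}. As long as $\|w\|\le2$,
\begin{equation}\label{ode}
\frac12\frac d{ds}\|w_-\|^2\le-\kappa\|w_-\|^2+\frac\kappa2\|w_-\|,
\qquad
\frac12\frac d{ds}\|w_+\|^2\ge\kappa\|w_+\|^2-\frac\kappa2\|w_+\|.
\end{equation}
At $s=s_0$ we have $w_+=f$ and $\|w_-\|\le1$.

Let $s^*(f)\le\oo$ be the supremum of those $s_1\ge s_0$ for which the
solution exists and $\|w_+\|\le1$ on $[s_0,s_1]$. By the first
inequality in \eqref{ode} and continuity, $\|w_-\|\le1$ and
$\|w\|\le\sqrt2$ on these intervals. So Proposition \ref{pap} applies to
them. If $s^*(f)<\oo$, then \eqref{b2} and \eqref{b3} show that $u$
extends beyond the corresponding time, and therefore
$\|w_+(s^*(f))\|=1$.

Suppose that $s^*(f)<\oo$ for all $f$ in the closed unit ball of $X$. By
\eqref{ode}, $\|w_+\|^2$ has a positive derivative at any
$s\le s^*(f)$ at which it equals $1$. So $\|w_+\|<1$ before $s^*(f)$,
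and $\|w_+\|>1$ just after it. By continuous dependence on the data,
$s^*$ is continuous. Also $s^*(f)=s_0$ when $\|f\|=1$. Then
$f\mapsto w_+(s^*(f))$ is a continuous retraction of the ball onto its
boundary, contrary to Brouwer's theorem. Hence $s^*(f)=\oo$ for some
$f$. \qed

\subsubsection{The blow-up rate and the blow-up set}

Let $u$ be the solution given by Proposition \ref{ptop}. By \eqref{b2},
\eqref{b3} and $\La\ge|\xi|^2+|z|^m$, it is bounded outside every
neighborhood of the origin. It remains to show that
\begin{equation}\label{lim}
\lim_{t\uparrow0}|t|^{\gamma\beta}\|u(\cdot,t)\|_{L^\oo(\Om)}
=V(0)^{-\beta}U_*.
\end{equation}

Let $U$ attain its maximum at $(\xi_*,t_*)$. Then $|\xi_*|^2<R(1-t_*)$.
Otherwise $|\xi_*|^2+ct_*\ge c$, and Proposition \ref{pU}(iii) would give
$U_*\le\ell_1c^{-\beta}$, against (iv). For $t$ near $0$, choose $z$ with
$|z|^q-t_*|z|^m=|t|$ and $|z|^q=(1+o(1))|t|$, and put
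$\xi=\sqrt\de\,\xi_*$. At this point $\tau=-t_*\de$, so the point lies in
$\cK$. Also $\de=(1+o(1))|t|^\gamma$. By \eqref{b1},
\[
v=(1+o(1))\,U_*\de^{-\beta}=(1+o(1))\,U_*|t|^{-\gamma\beta}.
\]
This is the lower bound in \eqref{lim}.

Consequently, for $t$ near $0$, $u(\cdot,t)$ attains its maximum at a
point of $B_{r/2}$, and \eqref{b3} gives $\La\le C|t|^\gamma$ there.
Since $\gamma>1$, at this point $x=o(1)$ and $\tau=o(1)|t|$, so again
$\de=(1+o(1))|t|^\gamma$. If the point lies in $\cK$, then
$v\le(1+o(1))U_*\de^{-\beta}$ by \eqref{b1}. If not, then
$v\le\bar v\le\ell_2(c\de)^{-\beta}<U_*\de^{-\beta}$. This proves
\eqref{lim}. After the time shift $t\mapsto t-t_0$ we obtain Theorem
\ref{thm1}. \qed

\section{Behavior of the Blow-Up Profile and Blow-Up Time}

Here we prove Theorems \ref{thm2} and \ref{thm3}. We keep the notation
of Section 2. Thus $u$ is the solution of Proposition \ref{ptop}, and it
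blows up at $(x,t)=(0,0)$.

\textbf{Proof of Theorem \ref{thm2}.} The limit \eqref{1.8} follows from
\eqref{v1lim}, because \eqref{b1} gives $|t|^\beta h=O(|t|^K)$ on
bounded sets of $Y$.

The estimate \eqref{1.7} says that $v\asymp\La^{-\beta}$ in
$\bar B_r\times[t_0/2,0)$. The upper bound is \eqref{b3}. In $\bar\cK$
the lower bound follows from \eqref{b1} and \eqref{v0}. Since $V>0$ in
$B_{2r}$, the function $u$ lies above the solution of the Dirichlet heat
equation in $B_{2r}$ with the same initial datum. Hence $v$ has a
positive lower bound on $\bar B_r\times[t_0/2,0)$. By Lemma \ref{lout},
$S_2\asymp\La$ outside $\cK$, and $\La$ is bounded away from zero on
$\{t=t_0/2\}$ and on $\{|x|=r\}$. So for small $\ve>0$ we have
$v\ge\ve S_2^{-\beta}$ on the parabolic boundary of
$(\cC\setminus\cK)\cap\{t\ge t_0/2\}$. As $F(\ve S_2^{-\beta})\le0$, this
inequality holds in the whole region. \qed

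\textbf{Proof of Theorem \ref{thm3}.} Now $u=v$ and $\vf=u(\cdot,t_0)$.
The assertion for $M\ge1$ follows by comparison.

We first claim that
\begin{equation}\label{fin}
\limsup_{t\uparrow0}u(x,t)\le\ell_2|\xi|^{-2\beta}\qquad
\mbox{for }x\in\Om,\ \xi\ne0.
\end{equation}
If $|x|\le r$, then $(x,t)\notin\cK$ for $t$ near $0$, and \eqref{fin}
follows from \eqref{b3}. The function $\ell_2(|\xi|^2+1)^{-\beta}$ is a
stationary supersolution by \eqref{id}. For small $|t_0|$ it dominates
$u$ on the parabolic boundary of $(\Om\setminus\bar B_r)\times(t_0,0)$,
by \eqref{b2}. This gives \eqref{fin} for $|x|>r$.

Let $0<M<1$, and let $u_M$ be the solution with $u_M(\cdot,t_0)=M\vf$.
We use a concave change of the unknown, as in \cite{bcmr}. For $\ve>0$
the function
\[
G(u)=u\,(1+\ve u^{p-1})^{-\beta}
\]
is increasing and concave, it is bounded by $\ve^{-\beta}$, and
$G'(u)u^p=G(u)^p$. So $G(u)$ is a supersolution. For small $\ve$ we have
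$G(\vf)\ge M\vf$, and therefore $u_M\le G(u)\le\ve^{-\beta}$ for $t<0$.
Thus $u_M$ extends beyond $t=0$, and by \eqref{fin}
\[
u_M(x,0)\le\ell_2\bigl(|\xi|^2+\ve\ell_2^{p-1}\bigr)^{-\beta}.
\]
By \eqref{id} and comparison,
\[
u_M(x,t)\le\ell_2\bigl(|\xi|^2+ct+\ve\ell_2^{p-1}\bigr)^{-\beta}
\qquad\mbox{for }t\ge0.
\]
Hence $u_M$ is global and tends to zero uniformly. \qed

\begin{thebibliography}{99}

\bibitem{av} S. B. Angenent, J. J. L. Vel\'azquez, Degenerate
neckpinches in mean curvature flow, J. Reine Angew. Math. 482 (1997),
15--66.

\bibitem{bcmr} H. Brezis, T. Cazenave, Y. Martel, A. Ramiandrisoa, Blow
up for $u_t-\Delta u=g(u)$ revisited, Adv. Differential Equations 1
(1996), 73--90.

\bibitem{bk} J. Bricmont, A. Kupiainen, Universality in blow-up for
nonlinear heat equations, Nonlinearity 7 (1994), 539--575.

\bibitem{cz} T. Cheng, G.-F. Zheng, Some blow-up problems for a
semilinear parabolic equation with a potential, J. Differential
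Equations 244 (2008), 766--802.

\bibitem{co} C. Collot, Nonradial type II blow up for the
energy-supercritical semilinear heat equation, Anal. PDE 10 (2017),
127--252.

\bibitem{cmr} C. Collot, F. Merle, P. Rapha\"el, Strongly anisotropic
type II blow up at an isolated point, J. Amer. Math. Soc. 33 (2020),
527--607.

\bibitem{cer} C. Cort\'azar, M. Elgueta, J. D. Rossi, The blow-up
problem for a semilinear parabolic equation with a potential, J. Math.
Anal. Appl. 335 (2007), 418--427.

\bibitem{dlmwz} M. del Pino, C.-C. Lai, M. Musso, J. Wei, Y. Zhou, New
type II finite time blow-up for the energy supercritical heat equation,
arXiv:2006.00716.

\bibitem{dmw} M. del Pino, M. Musso, J. Wei, Geometry driven type II
higher dimensional blow-up for the critical heat equation, J. Funct.
Anal. 280 (2021), 108788.

\bibitem{dmwz} M. del Pino, M. Musso, J. Wei, Y. Zhou, Collapsing-tube
type II blow-up for the energy-supercritical heat equation,
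arXiv:2607.16733.

\bibitem{fy} M. Fila, E. Yanagida, Homoclinic and heteroclinic orbits
for a semilinear parabolic equation, Tohoku Math. J. 63 (2011),
561--579.

\bibitem{gv} V. A. Galaktionov, J. L. V\'azquez, Continuation of blowup
solutions of nonlinear heat equations in several space dimensions, Comm.
Pure Appl. Math. 50 (1997), 1--67.

\bibitem{gk1} Y. Giga, R. V. Kohn, Asymptotically self-similar blow-up
of semilinear heat equations, Comm. Pure Appl. Math. 38 (1985),
297--319.

\bibitem{gk2} Y. Giga, R. V. Kohn, Characterizing blowup using
similarity variables, Indiana Univ. Math. J. 36 (1987), 1--40.

\bibitem{gms} Y. Giga, S. Matsui, S. Sasayama, Blow up rate for
semilinear heat equations with subcritical nonlinearity, Indiana Univ.
Math. J. 53 (2004), 483--514.

\bibitem{hv} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions
d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad.
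Sci. Paris S\'er. I Math. 319 (1994), 141--145.

\bibitem{lsu} O. A. Lady\v zenskaja, V. A. Solonnikov, N. N. Ural'ceva,
Linear and Quasilinear Equations of Parabolic Type, Amer. Math. Soc.,
Providence, 1968.

\bibitem{le} L. A. Lepin, Countable spectrum of eigenfunctions of a
nonlinear heat-conduction equation with distributed parameters,
Differ. Uravn. 24 (1988), 1226--1234.

\bibitem{mm1} H. Matano, F. Merle, On nonexistence of type II blowup for
a supercritical nonlinear heat equation, Comm. Pure Appl. Math. 57
(2004), 1494--1541.

\bibitem{mm2} H. Matano, F. Merle, Classification of type I and type II
behaviors for a supercritical nonlinear heat equation, J. Funct. Anal.
256 (2009), 992--1064.

\bibitem{mrs} F. Merle, P. Rapha\"el, J. Szeftel, On strongly
anisotropic type I blowup, Int. Math. Res. Not. (2020), 541--606.

\bibitem{mz} F. Merle, H. Zaag, Stability of the blow-up profile for
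equations of the type $u_t=\Delta u+|u|^{p-1}u$, Duke Math. J. 86
(1997), 143--195.

\bibitem{mtz} H. Miura, J. Takahashi, E. Zhanpeisov, Blow-up rate for
the subcritical semilinear heat equation in non-convex domains,
arXiv:2510.17229.

\bibitem{mi1} N. Mizoguchi, Type-II blowup for a semilinear heat
equation, Adv. Differential Equations 9 (2004), 1279--1316.

\bibitem{mi2} N. Mizoguchi, Nonexistence of type II blowup solution for
a semilinear heat equation, J. Differential Equations 250 (2011),
26--32.

\bibitem{pq} P. Pol\'a\v cik, P. Quittner, On the multiplicity of
self-similar solutions of the semilinear heat equation, Nonlinear Anal.
191 (2020), 111639; arXiv:1906.11159.

\bibitem{q} P. Quittner, Optimal Liouville theorems for superlinear
parabolic problems, Duke Math. J. 170 (2021), 1113--1136.

\bibitem{qs} P. Quittner, Ph. Souplet, Superlinear Parabolic Problems.
Blow-up, Global Existence and Steady States, 2nd ed., Birkh\"auser,
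Cham, 2019.

\bibitem{qs2} P. Quittner, Ph. Souplet, Oscillatory blow-up and gradient
estimates for semilinear heat equations, arXiv:2608.14257.

\bibitem{sc} R. Schweyer, Type II blow-up for the four dimensional
energy critical semi linear heat equation, J. Funct. Anal. 263 (2012),
3922--3983.

\bibitem{se} Y. Seki, Type II blow-up mechanisms in a semilinear heat
equation with critical Joseph--Lundgren exponent, J. Funct. Anal. 275
(2018), 3380--3456.

\end{thebibliography}

\end{document}
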